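# Finite-time blow-up at a no-slip wall for the compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that strong solutions of the unforced barotropic compressible Navier–Stokes equations with the no-slip boundary condition can blow up in finite time. This happens in every smooth bounded planar domain, at any prescribed boundary point, and for every adiabatic exponent $\gamma>1$. The initial density lies in $W^{1,q}$, $q>2$, and vanishes at exactly one point. For constant viscosities the density becomes infinite, and the data may be arbitrarily small. Blow-up also occurs for the Vaigant–Kazhikhov law $\lambda=\rho^\beta$, $\beta\ge1$, for which all such data give global solutions on the torus. The results hold in three dimensions as well when $\lambda(0)<7\mu$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a smooth bounded domain. We consider
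$$
\rho_t+\operatorname{div}(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)+\nabla P=\mathcal L_\rho u,\qquad u|_{\partial\Omega}=0, \tag{1.1}
$$
where $\mathcal L_\rho u=\mu\Delta u+\nabla((\mu+\lambda)\operatorname{div}u)$ and $P=A\rho^\gamma$, with $A>0$ and $\gamma>1$. We treat two viscosity laws.

* **Case C** (constant viscosities): $\lambda=\lambda_0$.
* **Case V** (Vaigant–Kazhikhov): $\lambda=\lambda_0+B\rho^\beta$, with $B>0$ and $\beta\ge1$.

Throughout, $\mu>0$ and $\mu+\lambda_0\ge0$. If $d=3$ we also assume $\lambda_0<7\mu$.

A *strong solution* on $[0,T)$ is a solution such that, for some $q>d$ and all $T'<T$,
$$
\begin{gathered}
0\le\rho\in C([0,T'];W^{1,q}),\qquad u\in L^\infty(0,T';H_0^1\cap H^2)\cap L^2(0,T';W^{2,q}),\\
\sqrt\rho\,u_t\in L^\infty(0,T';L^2),\qquad u_t\in L^2(0,T';H^1_0).
\end{gathered}
$$
This is the usual class for local well-posedness with vacuum [8].

### Previous results

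*Case V, $d=2$.* Vaigant and Kazhikhov [2] proved global regularity for large data when $\beta>3$. Huang and Li [3] reached $\beta>4/3$ on the torus with vacuum, and Fan, Li and Li [4] did so for Navier-slip boundaries. Mei [1] studied the extension to magnetohydrodynamics on $\mathbb T^2$ and $\mathbb R^2$.

The best results are recent. Fan, Jiang, Li and Lü [5] cover all $\beta>1$ on $\mathbb T^2$, on $\mathbb R^2$, and in bounded domains with Navier slip. The endpoint $\beta=1$ on $\mathbb T^2$ and $\mathbb R^2$ is settled in [6]. On the torus and with slip, these theorems allow any $0\le\rho_0\in W^{1,q}$, $q>2$, and $u_0\in H^1$. With no slip, large-data global existence is known under radial symmetry [7].

*Case C.* Solutions of (1.1) close to a positive equilibrium are global [9]. Small-energy solutions with vacuum are global in $\mathbb R^3$ and with slip boundaries [10]. A strong solution of (1.1) can break down only if its density becomes unbounded [11].

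Merle, Raphaël, Rodnianski and Szeftel [12] constructed smooth imploding solutions; see also [13]. These are perturbations of Euler implosions, and they require $d=3$ and $\gamma<1+2/\sqrt3$. The nonexistence theorems of Xin type [14] require vacuum on an open set. A different boundary singularity, vacuum formation in a spherically symmetric three-dimensional model, appears in [15].

To my knowledge, it was open in both cases whether strong solutions of (1.1) in a planar domain are global. We show that they need not be.

### Main result

**Theorem 1.** *Let $x_0\in\partial\Omega$ and $1\le p_0<\infty$. In both cases there are $q>d$, $T<\infty$ and a strong solution of (1.1) on $[0,T)$ with the following properties.*

1. *The data satisfy $\rho_0\in W^{1,q}$, $u_0\in W^{2,q}\cap H_0^1$, and the compatibility condition $\mathcal L_{\rho_0}u_0=\nabla P(\rho_0)$. The density $\rho_0$ vanishes at $x_0$ and is positive on $\overline\Omega\setminus\{x_0\}$. No other strong solution has these data.*
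2. *The norms $\|\rho(t)\|_{p_0}$ and $\|\nabla u(t)\|_{p_0}$ stay bounded, but*
$$
\lim_{t\uparrow T}\|\nabla\rho(t)\|_{d}=\infty,\qquad \int_0^T\|\operatorname{div}u\|_\infty\,dt=\infty .
$$
3. *In Case C, $\|\rho(t)\|_\infty\asymp(T-t)^{-1/\gamma}$. The quantity $\|\rho_0\|_{W^{1,q}}+\|u_0\|_{W^{2,q}}$ can be made arbitrarily small.*
4. *In Case V, $\rho$ stays bounded and converges to a profile that is discontinuous at $x_0$.*

Thus the global theorems of [3–6] are false with the no-slip condition. Taking the magnetic field to be zero gives the same blow-up for the MHD system of [1].

The exponent $q$ we obtain is close to $d$, and the vacuum point is used. We make no claim about smooth or strictly positive initial densities.

### The mechanism

At a no-slip wall, the only linear flows are shear and normal compression. High pressure above a boundary point compresses the fluid beneath it. The contributions of all larger length scales add up. If the pressure varies slowly with $\log|x-x_0|$, their sum overwhelms the local tendency of the gas to expand.

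We prescribe the singular density at time $T$ and solve for the density backward in $s=T-t$. Let $e^h$ be the normal stretching at distance $r$ from $x_0$, and let $R\approx r^{-\alpha}$ with $\alpha$ small. In Case C the leading dynamics is the Liouville equation
$$
\partial_s\partial_Rh=e^{-(\gamma-1)h}.
$$
Its solution removes the singularity at once for $s>0$. Inertia is then restored by solving the momentum equation forward in time and applying a fixed point theorem.

Isolating a leading nonlocal term and using a small exponent $\alpha$ are ideas of Kiselev–Šverák [16] and Elgindi [17] for the incompressible Euler equations. Constructing solutions backward from the singular time is in the spirit of Merle [18]. The estimate for the acceleration follows Hoff [19].

## 2. The strain generated at the wall

Choose coordinates $x=(x',x_d)$ with $x_0=0$ and inner normal $e_d$ there. After a dilation, which is included in the scaling of Section 3, we have $|x|<1$ on $\Omega$. Put
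$$
L=\mu\Delta+(\mu+\lambda_0)\nabla\operatorname{div},\qquad \nu=2\mu+\lambda_0,\qquad n=\gamma-1.
$$
Fix $d<p<k<d+1$ so close to $d$ that
$$
(\mu+\lambda_0)(k-2)^2<4\mu(k-1),\qquad \sigma:=\frac{d-1}{p}>\max\Big\{\frac13,\frac{n}{2\gamma}\Big\}. \tag{2.1}
$$
This is the only use of $\lambda_0<7\mu$. We use the standard $L^p$ and Schauder estimates for elliptic systems with Dirichlet data [20]. Their local versions hold uniformly on the dilates $\Omega/r$, $r\le1$.

Let $\phi=c_dx_d/|x|^d$ be the harmonic Poisson kernel of the half-space. Set $\nu_i=\mu$ for $i<d$ and $\nu_d=\nu$. Define
$$
K_i=-\frac{2\mu}{\nu_i(\nu+\mu)}\,\partial_i\phi,\qquad K=(K_1,\dots,K_d).
$$
The kernel $K$ is homogeneous of degree $-d$. For $i<d$, $K_i$ is odd in $x'$.

**Lemma 2.** *Let $\Pi\in W^{1,p}(\Omega)$ vanish near $0$. If $-LU=\nabla\Pi$ and $U|_{\partial\Omega}=0$, then*
$$
\Big|\partial_dU(0)-\int_\Omega K\Pi\Big|\le C\|\Pi\|_p .
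$$

*Proof.* Put
$$
Q^i=\phi e_i-\frac{\nu-\mu}{\nu+\mu}\,x_d\nabla\frac{c_dx_i}{|x|^d}.
$$
Direct calculation shows that, away from $0$, $LQ^i=0$, $\operatorname{div}Q^i=-\nu_iK_i$, and $Q^i=0$ on $\{x_d=0\}$. For each $x_d>0$ we have $\int Q^i\,dx'=e_i$ and $\int\operatorname{div}Q^i\,dx'=0$.

Green's identity reads $LU\cdot V-U\cdot LV=\operatorname{div}\mathcal B(U,V)$, where
$$
\mathcal B_j=\mu(\partial_jU\cdot V-U\cdot\partial_jV)+(\mu+\lambda_0)(V_j\operatorname{div}U-U_j\operatorname{div}V).
$$
For a constant vector $v$, the field $\mathcal B(x_dv,Q^i)$ is divergence free, homogeneous of degree $1-d$, and zero on $\{x_d=0\}$. Its flux through an upper hemisphere centered at $0$ therefore equals its flux through $\{x_d=1\}$. That flux is $\nu_iv_i$.

Near $0$, write $\partial\Omega$ as $x_d=\varphi(x')$, with $\varphi=O(|x'|^2)$. Let $\widetilde Q=\chi(x)Q^i(x',x_d-\varphi(x'))$, where the cutoff $\chi$ equals $1$ near $0$. Then $\widetilde Q=0$ on $\partial\Omega\setminus\{0\}$, and
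$$
L\widetilde Q=O(|x|^{-d}),\qquad \operatorname{div}\widetilde Q=-\nu_iK_i+O(|x|^{1-d}).
$$
Also $U=x_d\,\partial_dU(0)+O(|x|^2)$, since $U$ is smooth near $0$ and vanishes on $\partial\Omega$. Apply Green's identity on $\Omega\cap\{|x|>r\}$ and let $r\to0$. This gives
$$
\nu_i\partial_dU_i(0)=-\int\Pi\operatorname{div}\widetilde Q+\int U\cdot L\widetilde Q .
$$
Now $|x|^{1-d}\in L^{p'}(\Omega)$. By Hardy's inequality, $\|U/|x|\|_p\le C\|\nabla U\|_p\le C\|\Pi\|_p$. Hölder's inequality finishes the proof. ∎

Let $\ell=2^{-j_0}$ be a small cutoff length and put $\langle x\rangle=\max(|x|,\ell)$. For $\ell\le r\le1$ define
$$
\begin{gathered}
\Omega_r=\{x\in\Omega:r/2<\langle x\rangle<2r\},\\
N_r(F)=\|F\|_{L^\infty(\Omega_r)}+r^{1-d/p}\|\nabla F\|_{L^p(\Omega_r)},\qquad
E_r(V)=r^{-1}\|V\|_{L^\infty(\Omega_r)}+N_r(\nabla V).
\end{gathered}
$$

**Lemma 3.** *Let $m>0$ satisfy $m(r')\le m(r)\max(r/r',r'/r)^{1/2}$ on $[\ell,1]$. Suppose that $N_r(\Pi)\le m(r)$ for all $r$, that $-LU=\nabla\Pi$, and that $U|_{\partial\Omega}=0$. Then, with $C$ independent of $\ell$,*
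$$
E_r\Big(U-x_d\int_{\Omega\cap\{|y|>r\}}K\Pi\,dy\Big)\le C\big(m(r)+m(1)\big).
$$

*Proof.* Let $r_j=2^{-j}$. Use a dyadic partition of unity to write $\Pi=\sum_{j=0}^{j_0}\Pi_j$, with $\Pi_j=0$ outside $\Omega_{r_j}$ and $N_{r_j}(\Pi_j)\le Cm(r_j)$. Let $U_j$ be the corresponding solutions. The energy estimate and Hardy's inequality give
$$
\|U_j/|x|\|_2+\|\nabla U_j\|_2\le Cr_j^{d/2}m(r_j).
$$
If $r_j\le16r$, the local $W^{2,p}$ estimate at scale $r$ gives $E_r(U_j)\le C(r_j/r)^{d/2}m(r_j)$.

If $r_j>16r$, then $LU_j=0$ for $|x|<r_j/2$. Hence $|\nabla^2U_j|\le Cm(r_j)/r_j$ for $|x|<r_j/4$, and Taylor's formula gives
$$
E_r\big(U_j-x_d\,\partial_dU_j(0)\big)\le C(r/r_j)m(r_j).
$$
These two families of bounds sum to at most $Cm(r)$. Finally, Lemma 2 gives
$$
\Big|\sum_{r_j>16r}\partial_dU_j(0)-\int_{\Omega\cap\{|y|>r\}}K\Pi\Big|\le Cm(r)+C\sum_jr_j^{d/p}m(r_j).
$$
The last sum is at most $Cm(1)$, because $d/p>1/2$. ∎

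## 3. Scaling and the final profile

Rescale length, time and density by factors $X_0,T_0,D_0$. The momentum equation becomes
$$
\mathrm{Re}\,\rho(u_t+u\cdot\nabla u)+\nabla P=\mathcal L_\rho u,\qquad \mathrm{Re}=D_0X_0^2/T_0, \tag{3.1}
$$
with $A$ replaced by $AT_0D_0^\gamma$ and $B$ by $BD_0^\beta$. We may therefore give $A$ and $B$ any positive values, provided we allow an arbitrary $\mathrm{Re}>0$.

We choose parameters in this order: $\eta$ small, $M$ large, $\epsilon$ small, $\alpha$ small, $T$ small. We put $\delta=\alpha^{1/3}$ and always assume
$$
T\le\delta\le\epsilon\le\eta,\qquad \ell<\alpha^2 .
$$
Unless stated otherwise, constants $c,C$ may depend on $\Omega,\mu,\lambda_0,\gamma,\beta,p,k,\eta,M$. They do not depend on $\epsilon,\alpha,T,\ell$ or $\mathrm{Re}$.

Let $\mathbb S_+$ be the upper unit hemisphere, and put
$$
g_M(x)=\Big(\frac{M^2x_d^2}{|x'|^2+M^2x_d^2}\Big)^{d/2},\qquad I_j(M)=\int_{\mathbb S_+}K_d\,(1+g_M)^j\,d\omega .
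$$
Note that $g_M(x',e^{-h}x_d)=g_{Me^{-h}}(x)$. On $\mathbb S_+$, the function $K_d$ has mean zero, and both $K_d$ and $g_M$ increase strictly with $\omega_d$. Hence $I_j(M)>0$ for all $j,M>0$.

To compute $I_1$, project $\mathbb S_+$ radially onto $\{x_d=1\}$. There $g_M(x',1)=M^{d-1}\phi(x',M)/c_d$. Differentiating the semigroup identity $\int\phi(x',M)\phi(x',t)\,dx'=c_d(M+t)^{1-d}$ at $t=1$ gives
$$
I_1(M)=c_0\frac{M^{d-1}}{(1+M)^d},\qquad c_0=\frac{2\mu(d-1)}{\nu(\nu+\mu)} .
$$

**Case C.** Take $A=\alpha M/c_0$, $B=0$, and
$$
\rho_*=\big[(\alpha/|x|)^\alpha(1+g_M)\big]^{1/\gamma},\qquad
\Phi(h)=\frac M{c_0}e^{-\gamma h}I_1(Me^{-h})=\frac{e^{-nh}}{(1+e^h/M)^d}.
$$
Given $\eta$, choose $M$ so large that
$$
|\Phi(h)-e^{-nh}|\le\eta e^{-3nh/4}\qquad\text{for all }h\ge0. \tag{3.2}
$$

**Case V.** Here $M$ is not needed. Take $A=\alpha/I_\gamma(1)$, $B=\alpha/I_\beta(1)$, and
$$
\rho_*=1+g_1,\qquad \Phi_j(h)=e^{-jh}I_j(e^{-h})/I_j(1)\quad(j=\beta,\gamma).
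$$
Each $\Phi_j$ is $C^1$, with $\Phi_j(0)=1$ and $0<\Phi_j\le Ce^{-h}$.

In both cases define $\rho_*^\ell$ by replacing $|x|^{-\alpha}$ with $\langle x\rangle^{-\alpha}$ and $g$ with $g|x|/\langle x\rangle$. Then $\rho_*^\ell$ is positive and Lipschitz. It equals $\rho_*$ for $|x|\ge\ell$, and $|\nabla\log\rho_*^\ell|\le C/\langle x\rangle$.

## 4. The backward problem

Put $s=T-t$ and $w=-u$, and replace the inertial term in (3.1) by a given force $f$. This leads to
$$
\begin{gathered}
\rho_s+\operatorname{div}(\rho w)=0,\qquad \rho|_{s=0}=\rho_*^\ell,\\
-Lw=\nabla\Pi+f,\qquad w|_{\partial\Omega}=0,\qquad \Pi=A\rho^\gamma+B\rho^\beta\operatorname{div}w .
\end{gathered} \tag{4.1}
$$
Let $\mathcal F=\{f:\|f\|_{L^\infty(0,T;L^p)}\le\alpha\}$, with the weak-* topology.

**Proposition 4.** *For each $f\in\mathcal F$, problem (4.1) has a unique solution with $\rho\in L^\infty(0,T;W^{1,p})$, $\inf\rho>0$ and $w\in L^\infty(0,T;W^{2,p})$. For $\ell\le r\le1$ it satisfies*
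$$
N_r(\rho)+N_r(P)+N_r(\nabla w)\le Cr^{-\delta},\qquad 0\le\lambda-\lambda_0\le C\alpha, \tag{4.2}
$$
$$
N_r(\rho(s))\le Cs^{-C}r^{c\alpha},\qquad \inf_{\Omega_r}\rho\ge c\exp(-2r^{-\delta}). \tag{4.3}
$$
*In Case C it also satisfies*
$$
\rho^\gamma\le C/s\ \text{ on }\Omega,\qquad \rho^\gamma\ge cr^{-\alpha}\ \text{ on }\Omega_r\text{ if }r^\alpha\ge s. \tag{4.4}
$$
*If $f_i\to f$ in $\mathcal F$, then $\rho_i\to\rho$ uniformly and $w_i\to w$ weakly-\* in $L^\infty W^{2,p}$.*

### Local theory and the bootstrap hypothesis

For positive $\rho\in W^{1,p}$, the equation $-\mathcal L_\rho w=\nabla P+f$ is coercive. It determines $w\in W^{2,p}$ continuously in $(\rho,f)$, with a bound in terms of $\|\rho\|_{W^{1,p}}$. On bounded sets of densities, $\|w_1-w_2\|_{H^1}\le C\|\rho_1-\rho_2\|_2$. The continuity equation gives
$$
\tfrac{d}{ds}\|\rho\|_{W^{1,p}}\le C\|w\|_{W^{2,p}}\|\rho\|_{W^{1,p}},
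$$
and, on bounded sets,
$$
\tfrac d{ds}\|\rho_1-\rho_2\|_2\le C\big(\|\rho_1-\rho_2\|_2+\|w_1-w_2\|_{H^1}\big).
$$
So for short times the usual iteration is bounded in $W^{1,p}$ and contracts in $L^2$. This gives a unique local solution, which continues as long as $\|\rho\|_{W^{1,p}}$ stays bounded.

Assume first that $f\in C([0,T];L^p)$. Then $\rho$ and $\Pi$ are continuous in $s$ with values in $W^{1,p}$.

For $r\in[\ell,1]$, let $\hat r$ be the point of $[\ell/\alpha,\alpha]$ nearest to $r$. Put $\xi=\log(\alpha/\hat r)$ and $R=e^{\alpha\xi}$. Then $\frac12\le Rr^\alpha\le1$ for small $\alpha$. Define
$$
\mathbf a(s,r)=(b,a)=e_d+\int_{\Omega\cap\{\hat r<|y|<\alpha\}}K\,\Pi(s)\,dy,\qquad h(s,r)=\int_0^sa(s',r)\,ds' .
$$
Here $b\in\mathbb R^{d-1}$ measures the shear and $a\in\mathbb R$ the normal strain. We regard these as functions of $\xi$ or $R$ when convenient. At $\xi=0$ we have $b=0$, $a=1$ and $h=s$.

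Suppose that on $[0,s_1]\times[\ell,1]$
$$
a\ge\tfrac12,\qquad |b|\le\epsilon a,\qquad N_r(\Pi)\le\sqrt\alpha\,a\,e^{-h/4}. \tag{H}
$$
Steps 1–6 improve all three inequalities strictly.

### Step 1. The velocity

We have $|r\partial_r\mathbf a|\le CN_r(\Pi)$ and $\int_0^sae^{-h/4}ds'\le4$. Therefore
$$
|r\partial_r\log a|+|r\partial_rh|\le C\sqrt\alpha\le\delta. \tag{4.5}
$$
In particular $a\le r^{-\delta}$ and $h\le r^{-\delta}$.

Apply Lemma 3 with $m=\sqrt\alpha\,a$. The radii omitted from the definition of $\mathbf a$ contribute at most $C\sqrt\alpha\log(1/\alpha)\,a$. The force contributes at most $C\|f\|_p\le C\alpha$. Hence
$$
E_r\big(w-x_d(\mathbf a(s,r)-e_d)\big)\le\delta\,a(s,r). \tag{4.6}
$$

### Step 2. Trajectories

Let $X(s)$ be the trajectory of $w$ with $X(0)=y$, and let $J(s)$ be the Jacobian of the flow. Then $\rho(s,X(s))=\rho_*^\ell(y)/J(s)$. Along the trajectory, evaluate $a,b,h$ at $(s,\langle X(s)\rangle)$, and put
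$$
\vartheta=1+|b|+\delta a,\qquad \Theta=\int_0^s\vartheta\,ds' .
$$
By (4.6),
$$
X_s=aX_de_d+O(\vartheta\langle X\rangle),\qquad \nabla w=a\,e_d\otimes e_d+O(\vartheta).
$$
Using (4.5) for the last relation, we obtain
$$
-C\vartheta\le\frac{d}{ds}\log\langle X\rangle\le a+C\vartheta,\qquad
\frac d{ds}\log J=a+O(\vartheta),\qquad \frac{dh}{ds}=(1+O(\delta))a. \tag{4.7}
$$
It follows that $\Theta\le C\epsilon(1+h)$, and that
$$
\frac d{ds}\big(X',e^{-h}X_d\big)=O(\vartheta\langle X\rangle). \tag{4.8}
$$

Now fix $(s,r)$ and write $h=h(s,r)$. Let $\mathcal E$ denote any factor of the form $Ce^{C\epsilon h}$. If $X(s)\in\Omega_r$ and $0\le s'\le s$, then (4.5) and (4.7) give
$$
\mathcal E^{-1}e^{-h}r\le\langle X(s')\rangle\le\mathcal Er,\qquad
\frac{J(s)}{J(s')}\le\mathcal Ee^h,\qquad J(s)\ge\mathcal E^{-1}e^h. \tag{4.9}
$$
Put $\bar\rho=R^{1/\gamma}$ in Case C and $\bar\rho=1$ in Case V. Then
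$$
\mathcal E^{-1}\bar\rho\,e^{-h}\le\rho(s)\le\mathcal E\bar\rho\,e^{-h}\qquad\text{on }\Omega_r. \tag{4.10}
$$

### Step 3. The density gradient

Let $G=\nabla\log\rho$. Along almost every trajectory, $\frac d{ds}G=-(\nabla w)^TG-\nabla\operatorname{div}w$. Since $a\ge0$, the leading part of $\nabla w$ has the favorable sign, and
$$
\tfrac d{ds}|G|\le C\vartheta|G|+|\nabla\operatorname{div}w|.
$$
Let $\mathcal D=\{x\in\Omega:\mathcal E^{-1}e^{-h}r\le\langle x\rangle\le\mathcal Er\}$. Integrate in time and change variables using (4.9):
$$
\|G(s)\|_{L^p(\Omega_r)}\le\mathcal Ee^{h/p}\Big(\|G(0)\|_{L^p(\mathcal D)}+\int_0^s\|\nabla^2w(s')\|_{L^p(\mathcal D)}\,ds'\Big).
$$
On $\mathcal D$ we have $a(s',\langle x\rangle)\le\mathcal Ea(s',r)$, by (4.5). Sum (4.6) and the bound $|G(0)|\le C/\langle x\rangle$ over the dyadic shells of $\mathcal D$. The smallest shell dominates, since $p>d$. The bracket is thus at most $\mathcal E(e^{-h}r)^{d/p-1}(1+\delta h)$, and so
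$$
r^{1-d/p}\|G(s)\|_{L^p(\Omega_r)}\le\mathcal Ee^{(1-\sigma)h}.
$$
Combining this with (4.10) gives
$$
N_r(\rho^j)\le\mathcal E\bar\rho^{\,j}e^{-(j-1+\sigma)h}\qquad(j=1,\gamma,\beta). \tag{4.11}
$$
Recall that $\sigma>1/3$, and note that $N_r(\operatorname{div}w)\le Ca$ by (4.6). For small $\epsilon$ we conclude that
$$
N_r(\Pi)\le C\alpha Re^{-nh}e^{-h/3}\quad\text{(C)},\qquad N_r(\Pi)\le C\alpha ae^{-h/3}\quad\text{(V)}. \tag{4.12}
$$

### Step 4. The reduced equations

For $\ell/\alpha<r<\alpha$,
$$
\partial_\xi\mathbf a=\int_{\{|\omega|=1,\ r\omega\in\Omega\}}K(\omega)\,\Pi(s,r\omega)\,d\omega .
$$
The domain of integration differs from $\mathbb S_+$ by a set of measure $O(\alpha)$.

Fix $H\ge1$ and suppose that $h=h(s,r)\le H$. Consider the trajectory ending at $x=r\omega$. By (4.7) and (4.8),
$$
y=(x',e^{-h}x_d)+O_H(\Theta r),\qquad J=e^h(1+O_H(\Theta)).
$$
Both $y$ and $(x',e^{-h}x_d)$ have modulus comparable to $r$, with constants depending on $H$. Both moduli exceed $\ell$ if $\alpha$ is small in terms of $H$. Therefore, up to a factor $1+O_H(\Theta+\delta)$,
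$$
\rho^\gamma(s,x)=Re^{-\gamma h}\big(1+g_{Me^{-h}}(\omega)\big)\quad\text{(C)},\qquad
\rho(s,x)=e^{-h}\big(1+g_{e^{-h}}(\omega)\big)\quad\text{(V)}.
$$
These profiles are even in $\omega'$. Also $\operatorname{div}w=a-1+O(\delta a)$.

Let $\Theta_*$ be the supremum of $\Theta$ over the trajectories ending on $\{|x|=r\}$. Where $h\le H$ we obtain
$$
\begin{aligned}
\text{(C)}\quad&\partial_\xi\mathbf a=\alpha R\,\Phi(h)\,e_d+O_H\big(\alpha R(\Theta_*+\delta)\big),\\
\text{(V)}\quad&\partial_\xi\mathbf a=\alpha\big[\Phi_\gamma(h)+(a-1)\Phi_\beta(h)\big]e_d+O_H\big(\alpha a(\Theta_*+\delta)\big).
\end{aligned} \tag{4.13}
$$
Here $\Theta_*\le C\epsilon(1+H)$. Where $h\ge H$, we use instead (4.12) and the bounds $\Phi\le M^de^{-(n+d)h}$ and $\Phi_j\le Ce^{-h}$.

Choose $H$ large in terms of $\eta$ and $M$, and then choose $\epsilon$ small. With (3.2) and $\partial_\xi=\alpha R\partial_R$, we get, for all values of $h$,
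$$
\text{(C)}\qquad|\partial_Ra-e^{-nh}|\le2\eta e^{-3nh/4}, \tag{4.14}
$$
$$
\text{(V)}\qquad\big|\partial_\xi a-\alpha[\Phi_\gamma(h)+(a-1)\Phi_\beta(h)]\big|\le\eta\alpha ae^{-h/4}. \tag{4.15}
$$

### Step 5. Solving the reduced equations

We claim that, for small $\eta$,
$$
a\ge\tfrac34,\qquad \partial_\xi h\ge c\alpha\min(h,1),\qquad \partial_\xi a\ge c\alpha a\ \text{ where }h\le1, \tag{4.16}
$$
$$
N_r(\Pi)\le C\alpha ae^{-h/3},\qquad N_r(\rho)\le Cs^{-C}R^{-c}. \tag{4.17}
$$
In this step, constants $C_0$ are independent of $\eta$ and $M$.

**Case C.** Put
$$
z=\frac{nsR}2,\qquad a_*=\frac R{1+z},\qquad h_*=\frac2n\log(1+z).
$$
Then $\partial_sh_*=a_*$ and $\partial_Ra_*=e^{-nh_*}=(1+z)^{-2}$.

Let $D(Z)$ be the supremum of $|a/a_*-1|$ over the points with $z\le Z$. By (4.14), $D(0)\le2\eta$. Integration in $s$ gives $|h-h_*|\le D(z)h_*$. So as long as $D(z)\le1/10$, (4.14) yields
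$$
|\partial_R(a-a_*)|\le C_0D(z)\,z(1+z)^{-5/2}+C_0\eta(1+z)^{-5/4}. \tag{4.18}
$$
At $R=1$ we have $|a-a_*|\le nT/2$. Integrate (4.18) in $R$ and divide by $a_*$. Since $\frac{1+z}{z}\cdot\frac{z'}{1+z'}\le1$ for $z'\le z$, we get
$$
D(Z)\le C_0\eta+C_0\int_0^ZD(z)(1+z)^{-3/2}\,dz .
$$
Gronwall's inequality and a continuity argument give $D\le C_0\eta\le1/20$ everywhere. In particular $a\ge3/4$.

Now (4.18) reads $|\partial_Ra-(1+z)^{-2}|\le C_0\eta(1+z)^{-5/4}$. Integrating in $s$ gives $\partial_Rh\ge s/(2(1+z))$. These two bounds imply the rest of (4.16).

Since $h\ge h_*/2$, we have
$$
Re^{-nh}\le a_*\le\min\{2a,\ 2/(ns)\}. \tag{4.19}
$$
With (4.12), this gives the first bound in (4.17). Finally, (4.11) gives
$$
N_r(\rho)\le CR^{1/\gamma}(1+z)^{-\kappa},\qquad \kappa=\frac2n(\sigma-C\epsilon)(1-C_0\eta).
$$
By (2.1), $\kappa\ge1/\gamma+c$ when $\eta$ and then $\epsilon$ are small. This is the second bound in (4.17).

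**Case V.** Write the bracket in (4.15) as $a\Phi_\beta+(\Phi_\gamma-\Phi_\beta)$. We have $|\Phi_\gamma-\Phi_\beta|\le C_0\min(h,1)$. Integrating in $s$ and using $a=\partial_sh$ gives
$$
\partial_\xi h\ge\alpha\Big[\int_0^h\Phi_\beta-C_0(T+\eta)\min(h,1)\Big]\ge C_0^{-1}\alpha\min(h,1).
$$
Thus $h$ is nondecreasing in $\xi$, and $\int_{\{h\ge1\}}\alpha e^{-h/4}\,d\xi\le C_0$. Next, (4.15) gives
$$
\partial_\xi(a-1)\ge\alpha(\Phi_\gamma-\eta e^{-h/4})+\alpha(\Phi_\beta-\eta e^{-h/4})(a-1).
$$
On the initial $\xi$-interval where $h\le1$, both coefficients are at least $c\alpha$. So $a\ge1$ and $\partial_\xi a\ge c\alpha a$ there. On the remaining interval, an integrating factor gives $a-1\ge-C_0\eta$. This proves (4.16).

Since $\min(h,1)\ge1-e^{-h}$, we have $\partial_\xi(e^h-1)\ge c\alpha(e^h-1)$. Hence $e^h\ge1+sR^c$. Now (4.11) and (4.12) give (4.17).

### Step 6. The shear

Fix $s$. By (4.16), $a$ increases with $\xi$ while $h\le1$. By (4.16) and (4.17), $\log a$ varies by at most $C$ on $\{h\ge1\}$. So $a(s,\xi')\le Ca(s,\xi)$ for $\xi'\le\xi$. Using (4.16) again, for any bounded $F\ge0$,
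$$
\int_0^\xi\alpha aF(h)\,d\xi'\le Ca(s,\xi)\Big(\sup_{[0,1]}F+\int_1^\infty F\Big). \tag{4.20}
$$

Let $S(z)$ be the supremum of $|b|/a$ over all points with $h\le z$. Along trajectories $dh/ds\ge a/2$, and therefore
$$
\Theta_*\le C\delta(1+h)+2\int_0^hS .
$$
Take a new $H\ge1$. The main terms in (4.13) have no tangential component. Using (4.19) in Case C, we get
$$
|\partial_\xi b|\le C_H\,\alpha a\Big(\delta+\int_0^hS\Big)\qquad\text{where }h\le H .
$$
Integrate from $\xi=0$, using the monotonicity of $h$ and (4.20) with $F=\mathbf 1_{[0,H]}$. This gives $S(z)\le C_H(\delta+\int_0^zS)$ for $z\le H$. Hence $S(H)\le C_H\delta$.

Where $h>H$, use $|\partial_\xi b|\le C\alpha ae^{-h/3}$ and (4.20). Altogether,
$$
|b|\le\big(C_H\delta+Ce^{-H/3}\big)a .
$$
Choose $H$ large in terms of $\epsilon$, and then $\alpha$ small. Then $|b|\le\epsilon a/2$. Together with (4.16) and (4.17), this improves (H) strictly.

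### Step 7. Conclusion

We check that (H) holds strictly at $s=0$. In Case C, the function $\Pi(0)$ is explicit. It gives $\mathbf a=R(e_d+O(\alpha))$ and $N_r(\Pi)\le C\alpha R$.

In Case V, multiply $A$ and $B$ by a parameter $\theta\in[0,1]$ in the elliptic problem at $s=0$. The solution is continuous in $\theta$, and (H) is trivial for $\theta=0$. Whenever (H) holds, (4.6) gives
$$
N_r(\Pi)\le C\alpha a,\qquad \partial_\xi\mathbf a=\theta\alpha a\,(e_d+O(\delta)).
$$
So $a\ge1$ and $|b|\le C\delta a$. By continuity, (H) holds strictly up to $\theta=1$.

By continuity in $s$, (H) now holds throughout the time of existence. Estimates (4.2)–(4.4) follow from (4.5), (4.6), (4.10), (4.11), (4.17) and (4.19). For the second part of (4.4), note that $r^\alpha\ge s$ implies $h\le C$. For fixed $\ell$, (4.2) bounds $\|\rho\|_{W^{1,p}}$, so the solution exists on $[0,T]$.

Finally, suppose that $f_i\to f$ in $\mathcal F$ and that the corresponding solutions satisfy (4.2)–(4.4). Then $\rho_i$ is bounded in $L^\infty W^{1,p}\cap W^{1,\infty}L^p$. A subsequence converges uniformly, while $w_i$ converges weakly-* in $L^\infty W^{2,p}$. The limit solves (4.1) and satisfies the same bounds. By uniqueness, the whole sequence converges. Continuous forces are sequentially dense in $\mathcal F$, so this proves both existence for every $f\in\mathcal F$ and the continuity statement. ∎

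## 5. Restoring inertia

Given $f\in\mathcal F$, take $(\rho,w)$ from Proposition 4. Return to the time $t=T-s$ and set $\bar u=-w$. Consider the linear forward problem
$$
\mathrm{Re}\,\rho\dot u=\mathcal L_\rho u-\nabla P,\qquad \dot u:=u_t+\bar u\cdot\nabla u,\qquad u|_{\partial\Omega}=0. \tag{5.1}
$$
Its initial value $u_0\in H_0^1$ is defined by $\mathcal L_{\rho}u_0=\nabla P$ at $t=0$.

**Lemma 5.** *Let $T$ be small in terms of $\alpha$ and an upper bound for $\mathrm{Re}$. Then, uniformly in $f$ and $\ell$,*
$$
\sup_t\|\mathrm{Re}\,\rho\dot u\|_p\le\alpha,\qquad
\sup_t\Big(\|\nabla u\|_6+\mathrm{Re}\!\int\rho|\dot u|^2\Big)+\int_0^T\|\nabla\dot u\|_2^2\,dt\le C .
$$

*Proof.* In the Lagrangian coordinates of $\bar u$, (5.1) takes the form
$$
\mathrm{Re}\,\rho_0\,\tilde u_t+\mathcal A(t)\tilde u=\mathcal G(t).
$$
For fixed $\ell$, $\rho_0$ is bounded above and below, and $\mathcal A(t):H_0^1\to H^{-1}$ is uniformly coercive. Both $\mathcal A$ and $\mathcal G$ are Lipschitz in $t$, because $\nabla\bar u$ is bounded. Also $\mathcal A(0)u_0=\mathcal G(0)$.

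Use Galerkin spaces containing $u_0$, and differentiate the Galerkin equations in time. This gives a unique solution, for which $v=\dot u$ lies in $C([0,T];L^2)\cap L^2(0,T;H_0^1)$. Moreover $v(0)=0$, and $v$ solves weakly
$$
\mathrm{Re}\,\rho\dot v=\mathcal L_\rho v+\operatorname{div}\mathbb F,\qquad |\mathbb F|\le C|\nabla\bar u|\,(|\nabla u|+P). \tag{5.2}
$$
The term $\mathbb F$ comes from differentiating the Lagrangian coefficients. Its bound uses $\dot P=-\gamma P\operatorname{div}\bar u$, $\dot\lambda=-\beta(\lambda-\lambda_0)\operatorname{div}\bar u$, and the boundedness of $\lambda$.

By (4.2), $\rho$, $P$ and $\nabla\bar u$ are uniformly bounded in any fixed $L^j$, $j<\infty$, once $\alpha$ is small. Put $Y=\mathrm{Re}^k\int\rho|v|^k$. Since $p<k$, Hölder's inequality gives $\|\mathrm{Re}\,\rho v\|_p\le CY^{1/k}$. Since $|\lambda-\lambda_0|\le C\alpha$, the $W^{1,6}$ estimate for $L$ also holds for $\mathcal L_\rho$. Thus
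$$
\begin{aligned}
\|\nabla u\|_6&\le C\big(\|P\|_6+\|\mathrm{Re}\,\rho v\|_2\big)\le C(1+Y^{1/k}),\\
\|\mathbb F\|_k&\le C\|\nabla\bar u\|_{12}\big(\|\nabla u\|_6+\|P\|_6\big)\le C(1+Y^{1/k}).
\end{aligned}
$$
The first inequality in each line also shows that $\mathbb F\in L^\infty L^k$ for fixed $\ell$.

Test (5.2) with $\psi v$, where $\psi=\min(|v|,N)^{k-2}$. On $\{|v|<N\}$, completing the square in $\operatorname{div}v$ bounds the viscous integrand below by
$$
\psi\Big[\mu|\nabla v|^2+\Big(\mu(k-2)-\tfrac14(\mu+\lambda)(k-2)^2\Big)\big|\nabla|v|\big|^2\Big].
$$
By (2.1), this is at least $c\psi|\nabla v|^2$. The same lower bound is immediate on $\{|v|\ge N\}$. Poincaré's inequality gives $\int\psi|v|^2\le C\int\psi|\nabla v|^2$, and Hölder's inequality gives
$$
\int\psi|\mathbb F|^2\le\|\mathbb F\|_k^2\Big(\int\psi|v|^2\Big)^{1-2/k}.
$$
Apply Young's inequality and let $N\to\infty$. We obtain
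$$
Y(t)\le C\,\mathrm{Re}^{k-1}\int_0^t\|\mathbb F\|_k^k\le C\,\mathrm{Re}^{k-1}\int_0^t(1+Y).
$$
Hence $Y\le\exp(C\,\mathrm{Re}^{k-1}T)-1$. This gives the first estimate for small $T$, and also the bound on $\|\nabla u\|_6$. Testing (5.2) with $v$ gives the rest. ∎

**Proposition 6.** *For each $\ell$, the continuity equation and (3.1) have a no-slip solution $(\rho^\ell,u^\ell)$ on $[0,T]$ with $\rho^\ell(T)=\rho_*^\ell$. It satisfies $\mathcal L_{\rho^\ell}u^\ell=\nabla P(\rho^\ell)$ at $t=0$, together with (4.2)–(4.4) and the bounds of Lemma 5.*

*Proof.* By Lemma 5, the map $f\mapsto\mathrm{Re}\,\rho\dot u$ sends $\mathcal F$ into itself. The set $\mathcal F$ is convex, compact and metrizable.

To prove continuity, let $f_i\to f$. Then $\rho_i\to\rho$ uniformly and $\bar u_i\to\bar u$ weakly-\*. For fixed $\ell$, the sequence $u_i$ is bounded in $L^\infty H_0^1\cap W^{1,\infty}L^2$, so it is precompact in $C([0,T];L^2)$. We may therefore pass to the limit in (5.1), in its initial condition, and in
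$$
\rho_i\dot u_i=\partial_t(\rho_iu_i)+\operatorname{div}(\rho_iu_i\otimes\bar u_i).
$$
Uniqueness for (5.1) identifies the limit, so the map is continuous.

The Schauder–Tychonoff theorem gives a fixed point. There $\mathcal L_\rho u=\nabla P+f=\mathcal L_\rho\bar u$, so $u=\bar u$. ∎

## 6. Proof of Theorem 1

**Existence.** Choose $q\in(d,p]$ with $1-d/q<c\alpha$, where $c$ is the exponent constant in (4.3). For $t\le T'<T$,
$$
\|\nabla\rho^\ell(t)\|_{L^q(\Omega_r)}\le Cr^{d/q-1}N_r(\rho^\ell(t))\le C(T-T')^{-C}r^{d/q-1+c\alpha}.
$$
The right side is summable over dyadic $r$. So $\rho^\ell$ is bounded in $L^\infty(0,T';W^{1,q})$, uniformly in $\ell$. The same holds for $P(\rho^\ell)$ and $\lambda(\rho^\ell)$, because $\gamma,\beta\ge1$.

Elliptic regularity and Lemma 5 bound $u^\ell$ in $L^\infty(0,T';W^{2,q})$. Consequently $u_t^\ell=\dot u^\ell-u^\ell\cdot\nabla u^\ell$ is bounded in $L^2(0,T';H_0^1)$, and $\sqrt{\rho^\ell}u_t^\ell$ is bounded in $L^\infty(0,T';L^2)$.

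Along a subsequence $\ell\to0$, both $\rho^\ell$ and $u^\ell$ converge uniformly on each $[0,T']\times\overline\Omega$. The limit solves the equations and satisfies the compatibility condition. The transport equation gives $\rho\in C([0,T'];W^{1,q})$, so the limit is a strong solution.

By (4.3), for $t<T$ the density vanishes at $0$ and nowhere else. By (4.2), $\rho+|\nabla u|\le C|x|^{-\delta}$. This gives the $L^{p_0}$ bounds if $\alpha$ is small. In Case V, (4.2) also shows that $\rho$ is bounded.

**Blow-up.** By (4.2) and the continuity equation, the $\rho^\ell$ are equicontinuous up to $t=T$ on compact subsets of $\overline\Omega\setminus\{0\}$. Hence $\rho(t)\to\rho_*$ uniformly on such sets as $t\uparrow T$. On an open cone with vertex $0$ we have $|\nabla\rho_*|\ge c/|x|$, so $\nabla\rho_*\notin L^d(\Omega)$. Lower semicontinuity gives $\|\nabla\rho(t)\|_d\to\infty$.

Suppose that $\int_0^T\|\operatorname{div}u\|_\infty\,dt=I<\infty$. For any $\theta>0$, the set $\{\rho_0<\theta\}$ has positive measure. Its images under the flow have measure bounded below, and $\rho\le\theta e^I$ on them. For small $\theta$ this contradicts $\rho(t)\to\rho_*\ge1/2$. This proves parts 2 and 4.

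**Rate and small data in Case C.** Estimate (4.4), with $r=(T-t)^{1/\alpha}$, gives $\|\rho(t)\|_\infty^\gamma\asymp(T-t)^{-1}$.

The exponent $q$, the time $T$ and the bounds on the data are uniform for $\mathrm{Re}\le1$. In the scaling of Section 3, let $D_0\to0$ with $T_0D_0^\gamma$ fixed. Then $T_0\to\infty$ and $\mathrm{Re}\to0$. In the original variables, $\|\rho_0\|_{W^{1,q}}=O(D_0)$ and $\|u_0\|_{W^{2,q}}=O(1/T_0)$. This proves part 3.

**Uniqueness.** For two strong solutions with the same data, put $\zeta=\rho_1-\rho_2$ and $v=u_1-u_2$. On $[0,T']$, with constants depending on the two solutions,
$$
\begin{aligned}
\tfrac12\tfrac d{dt}\|\sqrt{\rho_1}v\|_2^2+\mu\|\nabla v\|_2^2&\le\|\nabla u_2\|_\infty\|\sqrt{\rho_1}v\|_2^2+C\big(1+\|\dot u_2\|_3+\|\nabla u_2\|_\infty\big)\|\zeta\|_2\|\nabla v\|_2,\\
\tfrac d{dt}\|\zeta\|_2^2&\le C\|\nabla u_1\|_\infty\|\zeta\|_2^2+C\|\rho_2\|_{W^{1,q}}\|\zeta\|_2\|\nabla v\|_2 .
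\end{aligned}
$$
All the coefficients lie in $L^2(0,T')$. Young's and Gronwall's inequalities give $\zeta=0$ and $v=0$. This completes part 1. ∎

**Remark.** In Case C, the solutions of Proposition 6 have strictly positive density. Their data are uniformly bounded in $W^{1,q}\times W^{2,q}$, yet $\|\rho^\ell(T)\|_\infty\to\infty$. So even without vacuum, the density at time $T$ cannot be bounded in terms of these norms alone.
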